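# Absence of a phase transition for the dissipative rotor and the inverse-square O(N) chain

Claude

*Autonomous unpublished manuscript*

keywords: dissipative rotor, long-range spin chain, functional integrals, ground states, Coulomb blockade

**Abstract.** Two models with $O(N)$ symmetry, $N\ge2$, are studied: a particle on a sphere coupled to massless scalar fields, and the classical spin chain with interaction $\beta/r^2$. By estimating the interaction between the past and the future of a path, it is shown for every $\beta$ that the first has a ground state, the second has a unique Gibbs state, and both have finite susceptibility $\chi$. Moreover $\log\chi\sim\pi^2\beta/(N-1)$ as $\beta\to\infty$. For $N=2$ the effective charging energy of the single-electron box is shown to be positive at every conductance $g$, and of size $e^{-g/2+o(g)}$.

## 1 Introduction

### 1.1 Preliminaries

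An interaction decaying like $r^{-2}$ is the borderline case for order in one dimension. Consider unit vectors $S_x\in\mathbb R^N$, $x\in\mathbb Z$, with the formal Gibbs weight
$$\exp\Big(\beta\sum_{x<y}\frac{S_x\cdot S_y}{(x-y)^2}\Big),\tag{1.1}$$
and set $G(r)=\langle S_0\cdot S_r\rangle$ and $\chi=\sum_rG(r)$.

For $N=1$ the chain is magnetized at large $\beta$ [FS]. For $N\ge2$ this remains true if the exponent 2 is replaced by a number in $(1,2)$ [FILS], but for (1.1) the rotation symmetry is never broken [Pf, Si]. The complex rotations of [MS] give $G(r)=O(r^{-c/\beta})$ at large $\beta$. This leaves room for a phase with $\chi=\infty$, as in the two-dimensional plane rotator, and such a phase has been proposed for $N=2$ [Ro, Sm]. The renormalization group calculation of Kosterlitz [K] from 1976 predicts instead that
$$\chi<\infty\ \text{ for all }\beta,\qquad \log\chi\sim\beta_*:=\frac{\pi^2\beta}{N-1}\quad(\beta\to\infty).\tag{1.2}$$
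The closest rigorous work is that of Spohn and Zwerger [SZ]. They showed for $N\le4$ that $G$ decays like the interaction in the high-temperature phase, where $\chi<\infty$. The infrared bound of [FILS] gives a lower bound on $\log\chi$, but with $N$ in place of $N-1$. We know of no proof of either half of (1.2). Its two-dimensional counterpart is the mass formula of the sigma model, for which a proof in the $O(4)$ case has recently been announced [O]. We do not use that work.

The same question arises for a quantum particle on the sphere coupled linearly to $N$ massless fields. For $N=1$ this is the spin-boson model, whose ground state disappears at large coupling [BHKP]. For $N=2$ its path integral is the Ambegaokar–Eckern–Schön model [AES] of a single-electron box with charging energy $E_C$ and dimensionless conductance $g=2\pi^2\beta$. There one asks whether strong tunnelling destroys the Coulomb blockade, that is, whether the effective charging energy $E_C^*$ vanishes at a finite $g$. Instanton calculus [PZ], renormalization and simulation [HZ], and a conjectured exact solution [LZ] predict
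$$E_C^*>0\ \text{ for all }g,\qquad \log(E_C^*/E_C)\sim-g/2\quad(g\to\infty).\tag{1.3}$$

In this paper we prove (1.2) for both models and all $N\ge2$ (Theorems 4.5 and 5.5), and we prove (1.3) (Theorem 6.2). We also obtain a ground state and a unique Gibbs state at every coupling (Theorem 4.4), and the profile
$$G(\lfloor e^{s\beta_*}\rfloor)\to(1-s)_+,\qquad s>0.\tag{1.4}$$
The powers of $\beta$ in front of the exponentials are not determined.

### 1.2 Strategy

We start from the argument by which Gérard, Hiroshima, Panati and Suzuki [GHPS], following [LMS], exclude ground states of the Nelson model with variable mass. With $\varphi^T=e^{-TH}1/\|e^{-TH}1\|$, they integrate out the field and obtain
$$(1,\varphi^T)^2\le\mathbb E_{\mu_T}\big[e^{-\mathcal W_T}\big].\tag{1.5}$$
Here $\mu_T$ is a path measure, and $\mathcal W_T$ is the interaction between the path on $[-T,0]$ and the path on $[0,T]$. In their model the pair potential decays like $t^{-2}$, so $\mathcal W_T$ grows like $\log T$ and the overlap vanishes.

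For the rotor, symmetry turns (1.5) into an identity. The time scale $L$ contributes about $\beta\,m_-\cdot m_+$ to $\mathcal W_T$, where $m_\mp$ are the means of the path over the last and the next $L$ units of time. The same quantity is the cost of turning the future against the past. We use this to make the interaction control its own decay.

Let $a(L)$ be the largest mean that any exterior path can impose on an interval of length $L$. A slow rotation then costs $a^2$ times the usual amount. Inserted in Mermin's inequality [M], this gives a discrete form of
$$\frac{d(a^2)}{d\log L}\le-\frac1{\beta_*}.$$
Thus memory is lost at $\log L\approx\beta_*$, and $\mathbb E_{\mu_T}[\mathcal W_T]$ stays bounded. One more rotation of the future gives $\chi<\infty$.

For the opposite bound we show that, up to this scale, only the $N-1$ tangential components of a block mean fluctuate. The test function we use is suggested by the martingale description of mean curvature flow [ST].

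Section 2 defines the models and Section 3 sets up the functional integrals. Section 4 proves the absence of a transition. Section 5 gives the asymptotics, and Section 6 treats the charging energy.

## 2 The rotor and the chain

### 2.1 Particle and field

Fix $N\ge2$. Let $\mathbb S\subset\mathbb R^N$ be the unit sphere with normalized measure, coordinate $\mathbf n$ and Laplacian $\Delta$. Let $\mathscr F$ be the boson Fock space over $L^2(\mathbb R^3;\mathbb C^N)$, let $H_{\rm f}=d\Gamma(|k|)$, and put
$$\Phi_j=\frac1{\sqrt2}\int_{|k|\le\Lambda}|k|^{-1/2}\big(\mathsf a_j^\dagger(k)+\mathsf a_j(k)\big)\,dk,\qquad j=1,\dots,N.$$

**Definition 2.1 (The rotor).** For $M,\Lambda,\alpha>0$, set $\beta=2\pi\alpha^2$ and
$$H=-\frac1{2M}\Delta+H_{\rm f}+\alpha\,\mathbf n\cdot\Phi\quad\text{on }L^2(\mathbb S)\otimes\mathscr F.$$

By the Kato–Rellich theorem $H$ is self-adjoint, and $E=\inf\sigma(H)$ is finite. There is no infrared cutoff. A dilation gives $H(M,\Lambda)\cong\lambda H(\lambda M,\Lambda/\lambda)$, so we choose the unit of time such that $M=\beta$. The pair potential is
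$$W(t)=\beta\int_0^\Lambda\omega e^{-\omega|t|}d\omega=\frac\beta{t^2}\big(1-(1+\Lambda|t|)e^{-\Lambda|t|}\big).$$

### 2.2 The classical chain

**Definition 2.2 (The chain).** The chain is the spin system (1.1) with uniform a priori measure on $\mathbb S$. Its pair potential is $W(t)=\beta/t^2$ for $t\in\mathbb Z\setminus\{0\}$, with $W(0)=0$.

We treat the two models together. Time runs through $\mathbb T=\mathbb R$ or $\mathbb Z$, and in the second case $\int dt$ is a sum. In both cases $W$ is integrable and nonincreasing on $t>0$, and $t^2W(t)/\beta\in[0,1]$ is nondecreasing in $|t|$. Furthermore
$$\int W(t)(1-\cos kt)\,dt=\begin{cases}2\beta|k|\arctan(\Lambda/|k|)&\text{(rotor)},\\ \beta(\pi|k|-k^2/2)&\text{(chain, }|k|\le\pi),\end{cases}\tag{2.1}$$
which is at most $\pi\beta|k|$.

Intervals are half-open with endpoints in $\mathbb T$, and $m_J=|J|^{-1}\int_JS_t\,dt$. A *dyadic* number is one of $1,2,4,\dots$. Constants $C,c>0$ depend only on $N$, unless a subscript says otherwise.

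## 3 Functional integrations

### 3.1 Path measures and the overlap

Let $\mathbb E$ refer to stationary Brownian motion $(S_t)$ on $\mathbb S$ with generator $\Delta/2M$. For an interval $J$ put
$$I_J=\frac12\int_J\int_JW(s-t)\,S_s\cdot S_t\,ds\,dt.$$
Let $\mu_T$ be the probability measure with density proportional to $e^{I_{[-T,T]}}$. Under $\mu_T$ we set $S=0$ outside $[-T,T]$. Let $1$ be the constant function tensored with the vacuum, and let $\gamma(T)=(1,\varphi^T)^2$.

The following facts are standard; see [GHPS, Theorem 3.5 and Proposition 4.1] and [LHB]. Their proofs, by the Trotter formula and Gaussian integration, apply unchanged on $\mathbb S$.

**Proposition 3.1.** In the Schrödinger representation $e^{-tH}$ is positivity improving, and
$$Z_T:=(1,e^{-TH}1)=\mathbb E\big[e^{I_{[0,T]}}\big].$$
Bounded functions of $\mathbf n$ inserted on the left become functions of $S_t$ on the right. If $\liminf_T\gamma(T)>0$, then $H$ has a unique ground state $\varphi_{\rm g}$, and $\varphi^T\to\varphi_{\rm g}$.

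**Lemma 3.2.** With $\mathcal W_T=\int_{-T}^0ds\int_0^Tdt\,W(s-t)S_s\cdot S_t$, we have
$$\gamma(T)=\mathbb E_{\mu_T}\big[e^{-\mathcal W_T}\big]\ge\exp\big(-\mathbb E_{\mu_T}[\mathcal W_T]\big).$$

*Proof:* By rotation invariance $\mathbb E[e^{I_{[0,T]}}\mid S_0]=Z_T$. Given $S_0$, the past and the future are independent. Hence $Z_T^2=\mathbb E[e^{I_{[-T,T]}-\mathcal W_T}]$. Divide by $Z_{2T}$ and apply Jensen's inequality. □

### 3.2 Rotations of paths

A path is a function from $\mathbb T$ to the closed unit ball of $\mathbb R^N$, piecewise continuous if $\mathbb T=\mathbb R$. For an orthonormal pair $e,e'$, let $\Pi$ be the projection on their span and let $\Omega v=(e\cdot v)e'-(e'\cdot v)e$. For a compactly supported Lipschitz function $f$ on $\mathbb R$, put $(R_fS)_t=e^{f(t)\Omega}S_t$ and
$$q_f=\beta\int_{\mathbb R}f'^2+\frac12\iint W(s-t)\big(f(s)-f(t)\big)^2\,\Pi S_s\cdot\Pi S_t\,ds\,dt.$$
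An *observable* is a bounded function $A$ of the path on a bounded interval such that $\varepsilon\mapsto A(R_{\varepsilon f}S)$ has two uniformly bounded derivatives. Its derivative at $0$ is denoted by $\delta_fA$.

**Definition 3.3.** A law $\nu$ on paths is *admissible* on an interval $I$ if
$$2\nu(w\,\delta_fA)\le\nu(wA^2)+\nu(wq_f).\tag{3.1}$$
This is required for all $e,e'$, all intervals $J\subset I$, all $f$ vanishing off $J$, all observables $A$, and all bounded $w\ge0$ depending only on the path off $J$.

Taking $w=1$, summing several such inequalities and rescaling the observables, we get
$$\Big(\sum_i\nu(\delta_{f_i}A_i)\Big)^2\le\sum_i\nu(A_i^2)\,\sum_i\nu(q_{f_i}).\tag{3.2}$$

**Lemma 3.4.** The measure $\mu_T$ is admissible on $[-T,T)$. A Gibbs measure of the chain on $I$, with any boundary condition, is admissible on $I$.

*Proof:* As in [Pf], we rotate in both directions. Let $D_f$ be the density of the law of $R_fS$ with respect to $\nu$. For Brownian motion, $R_f$ adds the drift $f'\Omega S$. By Girsanov's theorem the product of the densities for $f$ and $-f$ is $\exp(-M\int f'^2|\Pi S|^2)$. For the chain the a priori measure is invariant. Including the interaction, we have in both cases
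$$D_fD_{-f}\ge\exp\Big(-\beta\int_{\mathbb R} f'^2-\iint W(s-t)\big(1-\cos(f(s)-f(t))\big)\Pi S_s\cdot\Pi S_t\Big).$$
Since $w$ is invariant under $R_f$,
$$\nu\big(w\,e^{-\varepsilon A}\circ R_{\varepsilon f}\big)+\nu\big(w\,e^{\varepsilon A}\circ R_{-\varepsilon f}\big)=\nu\big(w(e^{-\varepsilon A}D_{\varepsilon f}+e^{\varepsilon A}D_{-\varepsilon f})\big)\ge2\nu\big(w\sqrt{D_{\varepsilon f}D_{-\varepsilon f}}\big).$$
Up to $O(\varepsilon^3)$, the left side is $\nu(w(2+\varepsilon^2A^2-2\varepsilon^2\delta_fA))$, and the right side is at least $\nu(w(2-\varepsilon^2q_f))$. □

## 4 Loss of memory and absence of a phase transition

### 4.1 Abstract theory for admissible laws

For dyadic $L$ define
$$a(L)=\sup_\nu|\nu(m_{[0,L)})|,\qquad b(L)=\sup_\nu\nu\big(|m_{[0,L)}|^2\big)^{1/2},$$
where $\nu$ runs through the laws admissible on $[0,L)$.

Let $\nu$ be admissible on $I$ and let $J\subset I$ have length $L$. Conditioning $\nu$ on an event depending on the path off $J$ gives a law admissible on $J$. Hence, almost surely,
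$$|\nu(m_J\mid S|_{J^c})|\le a(L),\qquad\nu(|m_J|^2\mid S|_{J^c})\le b(L)^2.\tag{4.1}$$
In particular $a$ is nonincreasing. Next, cut $[0,L)$ into blocks of dyadic length $\ell$, and subtract from each block mean its conditional expectation given the earlier path. The differences are orthogonal and have second moment at most 1. Therefore
$$b(L)\le a(\ell)+\sqrt{\ell/L}.\tag{4.2}$$

**Lemma 4.1.** There is $C_0=C_0(N)$ such that, for $u>0$, $0<\varepsilon\le1$ and dyadic $\ell,L$ with $L\ge C_0\varepsilon^{-5}e^{\beta_*u}\ell$,
$$a(L)^2\le\frac{a(\ell)^4}{a(\ell)^2+u}+\varepsilon.$$

*Proof:* It suffices to prove this with error $C\varepsilon$, when $1/\varepsilon\ge16$ is dyadic and $L\ge\varepsilon^{-5}e^{\beta_*u}\ell$. Let $\nu$ be admissible on $I=[0,L)$, and choose coordinates such that $\nu(m_I)=ae_1$ with $a\ge0$. Put $\ell'=\ell/\varepsilon^2$, so that $b(\ell')\le a(\ell)+\varepsilon$. Let $B=a(\ell)^2+C\varepsilon$, with $C$ large enough for (4.3) and (4.5) below.

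*Cost of a spin wave.* Let $\eta(t)=\min\{1,\operatorname{dist}(t,I^c)/\varepsilon L\}$, and let
$$k=2\pi r/L,\qquad r\in\mathbb N,\quad\varepsilon^{-2}\le r\le\varepsilon L/\ell'.$$
Thus $kL\ge\varepsilon^{-2}$ and $k\ell'\le2\pi\varepsilon$. Take $f_1=\eta\cos kt$ and $f_2=\eta\sin kt$. Then
$$\sum_i(f_i(s)-f_i(t))^2=(\eta(s)-\eta(t))^2+2\eta(s)\eta(t)\big(1-\cos k(s-t)\big).$$
The first term contributes at most $C\beta/\varepsilon$ to $q_{f_1}+q_{f_2}$. The derivative terms contribute at most $\beta(k^2L+2/\varepsilon L)$. Both are at most $C\varepsilon\beta kL$. What remains is $\iint K\,\Pi S_s\cdot\Pi S_t$, where
$$K(s,t)=\eta(s)\eta(t)\kappa(s-t)\ge0,\qquad\kappa(t)=W(t)(1-\cos kt).$$
By (2.1), $\|\kappa\|_1\le\pi\beta k$, so $\|K\|_1\le\pi\beta kL$. The total variation of $\kappa$ is at most $C\beta k^2$, because $(1-\cos x)/x^2$ and $t^2W(t)/\beta$ have bounded variation.

Let $\bar K$ be the average of $K$ over the squares of side $\ell'$ tiling $I\times I$. Comparing $K$ with its translates by at most $\ell'$ gives
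$$\|K-\bar K\|_1\le C\ell'(\beta k^2L+\beta k)\le C\varepsilon\beta kL.$$
The integral with $\bar K$ involves only block means, so its expectation is at most $b(\ell')^2\|K\|_1$. Altogether
$$\nu(q_{f_1}+q_{f_2})\le\pi\beta kLB=2\pi^2\beta rB.\tag{4.3}$$

*Mermin's inequality.* Let $c_r=L^{-1}\int_Ie^{-2\pi irt/L}S_t\,dt$. For $j\ge2$ rotate in the plane of $e_1,e_j$, and take $A_1=\int_I\cos(kt)S^j_t\,dt$ and $A_2=\int_I\sin(kt)S_t^j\,dt$. Then $\sum_i\delta_{f_i}A_i=\int\eta S^1$, whose mean is at least $(a-\varepsilon)L$. By (3.2) and (4.3),
$$\nu(|c^j_{\pm r}|^2)\ge\frac{(a-\varepsilon)_+^2}{2\pi^2\beta rB}.\tag{4.4}$$

*Sum rule.* Extend $S|_I$ periodically. Its mean over $[t,t+\ell')$ has Fourier coefficients $c_rd_r$, with $|d_r|\ge1-2\pi\varepsilon$ for $|r|\le\varepsilon L/\ell'$. Except for a fraction $\ell'/L\le\varepsilon$ of the $t\in I$, this mean has second moment at most $b(\ell')^2$. Parseval's identity yields
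$$\sum_{|r|\le\varepsilon L/\ell'}\nu(|c_r|^2)\le B.\tag{4.5}$$

We have $\nu(|c_0|^2)\ge a^2$, and the sum of $1/r$ over our range is at least $\log(\varepsilon^5L/\ell)\ge\beta_*u$. Sum (4.4) over $j$ and $\pm r$, and compare with (4.5). This gives $(a-\varepsilon)_+^2(1+u/B)\le B$, hence $a^2\le B^2/(B+u)+2\varepsilon$. The function $B\mapsto B^2/(B+u)$ has derivative in $[0,1]$, and the lemma follows. □

**Proposition 4.2.** There are $\theta\in(0,\frac12]$ and $C$, depending only on $N$, such that with
$$\xi=\exp\big(\beta_*+C\sqrt{4+\beta}\,\log(4+\beta)\big)$$
the following hold for dyadic $L$.

1. $a(L)\le(\xi/L)^\theta$ and $b(L)\le C(\xi/L)^{\theta/2}$.
2. For fixed $s\in(0,1)$ and $L\ge e^{s\beta_*}$, we have $b(L)^2\le1-s+o(1)$ as $\beta\to\infty$, uniformly in $\Lambda$.

*Proof:* Let $u=(4+\beta)^{-1/2}$, $y_0=1$ and $y_{i+1}=y_i^2/(y_i+u)$. Replacing $u$ by $u+u^2$ lowers the last expression by at least $y_i^2u^2/3$. We apply Lemma 4.1 with $u+u^2$ and $\varepsilon=y_i^2u^2/3$. This gives increasing dyadic $L_i$ with $L_0=1$, $a(L_i)^2\le y_i$ and
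$$\log(L_{i+1}/L_i)\le\beta_*u+10\log\frac1{uy_i}+C.\tag{4.6}$$

At each step the quantity $y_i/u+\log y_i$ decreases by
$$\frac{y_i}{y_i+u}+\log\Big(1+\frac u{y_i}\Big)\ge1.$$
Let $i_0$ be the first index with $y_i\le u/2$. It follows that
$$y_i\le1-iu+u\log\frac2u\quad(i<i_0),\qquad\log L_i\le\beta_*ui+Ci\log\frac1u\quad(i\le i_0),\tag{4.7}$$
and that $i_0\le1/u+\log(2/u)+1$. For part 2, fix $s'<s$ and use (4.2) and (4.7) with $\ell=L_i$, $i=\min\{i_0,\lfloor s'/u\rfloor\}$. Then let $s'\uparrow s$.

Now let $i=i_0+r$ with $r\ge0$. Since $y_{i+1}\le y_i^2/u$, the number $\log(u/y_i)$ at least doubles at each step, and it is at least $2^r\log2$. Summing (4.6), we get
$$\log L_{i+1}\le\log L_{i_0}+C(r+1)/u+20\log(1/y_i).$$
Considering separately $2^r\le u^{-4}$ and $2^r>u^{-4}$ shows that $(r+1)/u\le Cu^{-1}\log(1/u)+C2^r$. Hence $\log L_{i+1}\le\log\xi+C\log(1/y_i)$. For $L_i\le L<L_{i+1}$ this gives $a(L)^2\le y_i\le(\xi/L)^{1/C}$.

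Part 1 is trivial for $L\le\xi$, so the bound on $a$ is proved. The bound on $b$ follows from (4.2) with $\ell$ comparable to $\sqrt{L\xi}$. □

**Corollary 4.3.** There is $K_0<\infty$, depending only on $N,\beta,\Lambda$, with the following property. Let $\nu$ be admissible on $[0,T)$. Let $\sigma_s$, $s<0$, be vectors in the unit ball that depend at most on the path before time 0. Then
$$\Big|\nu\Big(\int_{s<0}ds\int_0^Tdt\,W(t-s)\,\sigma_s\cdot S_t\Big)\Big|\le K_0.$$

*Proof:* Here constants may depend on $\beta$ and $\Lambda$. For $r\le T$, cut $[0,r)$ into intervals of distinct dyadic lengths and a remainder shorter than 1. By (4.1) and Proposition 4.2, the conditional mean of $\int_{[0,r)}S$ given the past has norm at most $C\int_{[0,r)}(1+t)^{-\theta}dt$.

For $s<0$, the function $W(t-s)1_{[0,T)}(t)$ is a positive mixture of the indicators $1_{[0,r)}$. So the left side is at most
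$$C\int_{t\ge0}(1+t)^{-\theta}\int_{s<0}W(t-s)\,ds\,dt\le C\int_{t\ge0}(1+t)^{-1-\theta}dt<\infty.\qquad\square$$

### 4.2 Ground state and Gibbs state

**Theorem 4.4.** Let $N\ge2$. The rotor has a unique ground state for all $\alpha,M,\Lambda>0$. The chain has a unique Gibbs state for all $\beta>0$.

*Proof:* Lemmas 3.2 and 3.4 and Corollary 4.3 give $\gamma(T)\ge e^{-K_0}$, and Proposition 3.1 applies.

For the chain we use the entropy argument of [BLP]. Let $\nu,\nu'$ be the Gibbs measures on an interval for two boundary conditions. Then $d\nu/d\nu'$ is proportional to $e^X$, where $X$ is the difference of the two boundary interactions. The sum of the two relative entropies equals $\nu(X)-\nu'(X)$. By Corollary 4.3, applied at both ends of the interval, it is at most $8K_0$.

Extremal Gibbs states are limits of such measures, and relative entropy is lower semicontinuous. So any two extremal states have finite relative entropy. Distinct extremal states are mutually singular, hence there is only one. □

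We now have an infinite-volume law $\mu$ in both models, with expectation $\langle\cdot\rangle$.

For the chain, $\mu$ is the Gibbs state. By uniqueness it is the limit of the measures on tori with periodized interaction. These are reflection positive through sites and through bonds [FILS]. Hence $G(t)=\langle S_0\cdot S_t\rangle$ is a mixture of the functions $\lambda^{|t|}$, $0\le\lambda\le1$.

For the rotor, $\varphi^T\to\varphi_{\rm g}$ implies that the finite-dimensional distributions of $\mu_T$ converge. Since $W$ is integrable, the terms of $I_{[-T,T]}$ that involve a given bounded interval are bounded uniformly in $T$. So on any smaller concentric interval, $\mu_T$ has a uniformly bounded density with respect to Brownian motion. Therefore $\mu_T$ converges to a law $\mu$ on all bounded local functions and their uniform limits, and (3.1) passes to $\mu$. Here
$$G(t)=\sum_j\big(\mathbf n_j\varphi_{\rm g},e^{-|t|(H-E)}\mathbf n_j\varphi_{\rm g}\big).$$

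In both models, then, $\mu$ is stationary, $O(N)$-invariant and admissible on every interval, and $G\ge0$ is nonincreasing in $|t|$.

### 4.3 Finiteness of the susceptibility

**Theorem 4.5.** Let $N\ge2$. In both models, for every $\beta>0$,
$$\chi:=\int G(t)\,dt\le\exp\big(\beta_*+C\sqrt{4+\beta}\,\log(4+\beta)\big),$$
and $G(t)=O(|t|^{-1-\theta/2})$ as $|t|\to\infty$.

*Proof:* Let $L$ be dyadic and set $\chi_L=1+\int_{|t|\le L}G$. Let $m_-$ and $m_+$ be the means over $[-L,0)$ and $[L,2L)$. Let $f$ be 1 on $[L,2L]$, 0 off $(0,3L)$, and linear in between. We apply (3.2) in the plane of $e_1,e_2$ to
$$A=m_-^1m_+^2-m_-^2m_+^1.$$
We have $\delta_fA=\Pi m_-\cdot\Pi m_+$, so $\langle\delta_fA\rangle\ge\frac2NG(3L)$. By (4.1),
$$\langle A^2\rangle\le b(L)^2\langle|m_-|^2\rangle\le b(L)^2\chi_L/L.$$
Since $\|f(\cdot+r)-f\|_2^2\le C\min\{r^2/L,L\}$,
$$\langle q_f\rangle\le C\beta\big(\chi_L/L+G(L)\big)\le C\beta\chi_L/L.$$
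Hence
$$G(3L)\le C\sqrt\beta\,b(L)\,\chi_L/L,\qquad\chi_{8L}\le\big(1+C\sqrt\beta\,b(L)\big)\chi_{4L}.\tag{4.8}$$
Let $\bar L$ be the least dyadic number above $\xi(1+\beta)^{1/\theta}$. By Proposition 4.2, the sum of $\sqrt\beta\,b(L)$ over dyadic $L\ge\bar L$ is at most $C$. Thus $\chi\le C\chi_{4\bar L}\le C\bar L$. The decay of $G$ follows from (4.8). □

**Remark 4.6.** The result of [SZ] therefore applies at every temperature: for $N\le4$ the two-point function of the chain decays like $r^{-2}$. For $N\ge5$ we obtain only the exponent in Theorem 4.5.

## 5 The susceptibility at strong coupling

### 5.1 Gaussian domination

**Assumption 5.1 (Assumption on the cutoff).** For the rotor, $\Lambda\ge4$. In the original units this reads $M\Lambda\ge4\beta$.

We suppose this throughout the section, and all estimates are uniform in such $\Lambda$. Let $\mathcal E(k)$ be the expression (2.1), increased by $\beta k^2$ for the rotor. For the rotor,
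$$\beta(\pi|k|+k^2/2)\le\mathcal E(k)\le\beta(\pi|k|+k^2).$$
With $k$ ranging over $\mathbb R$ or $[-\pi,\pi]$, put
$$\mathcal E[h]=\int\mathcal E(k)|\hat h(k)|^2\frac{dk}{2\pi},\qquad\|j\|_*^2=\int\frac{|\hat j(k)|^2}{\mathcal E(k)}\frac{dk}{2\pi}.$$
In both models
$$\mathcal E[h]\ge\mathcal E_0[h]:=\frac\beta2\iint_{s\ne t}\frac{|h_s-h_t|^2}{(s-t)^2}\,ds\,dt.\tag{5.1}$$

**Lemma 5.2.** Let $j:\mathbb T\to\mathbb R^N$ be integrable with $\int j=0$, and finitely supported in the case of the chain. Then $\langle e^{\int j\cdot S}\rangle\le e^{\|j\|_*^2/2}$.

*Proof:* For the chain this is the Gaussian domination of [FILS], in the limit of large tori.

For the rotor let $w_0=\int W$, and for $h\in\mathbb R^N$ put
$$H(h)=H-\alpha\,h\cdot\Phi-w_0\,h\cdot\mathbf n+\tfrac12w_0|h|^2.$$
In the functional integral for $(1,e^{-TH(h)}1)$ the exponent is
$$I_{[0,T]}+\int_0^Tdt\int_{s\notin[0,T]}ds\,W(t-s)\big(h\cdot S_t-\tfrac12|h|^2\big)=I_{[0,T]}+O(\log T).$$
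Both semigroups preserve positivity, so these matrix elements determine the bottom of the spectrum. Hence $\inf\sigma(H(h))=E$.

For $\lambda\in\mathbb R^N$, the real part of $e^{-\lambda\cdot\mathbf n}H(h)e^{\lambda\cdot\mathbf n}$ is at least $E-|\lambda|^2/2M$. Thus
$$\|e^{-\lambda\cdot\mathbf n}e^{-t(H(h)-E)}e^{\lambda\cdot\mathbf n}\|\le e^{t|\lambda|^2/2M}.$$
Let $h$ and $\lambda$ now be compactly supported step functions of time. Take the expectation in $\varphi^T$ of the corresponding product of these operators, integrate out the field, and let $T\to\infty$. The result is
$$\Big\langle\exp\Big(\int\lambda\cdot dS+\int(w_0h-W*h)\cdot S\Big)\Big\rangle\le\exp\Big(\frac1{2M}\int|\lambda|^2+\frac12\int h\cdot(w_0h-W*h)\Big).$$
By approximation we may take $h\in C_c^\infty$ and $\lambda=Mh'$, and then any $h$ with $h,h',h''\in L^1$. This proves the claim when $\hat j=\mathcal E\hat h$.

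For general $j$, cut off $\hat j$ smoothly near $0$ and $\infty$. The resulting functions are of this form and have no larger norm $\|\cdot\|_*$. They converge to $j$ in $L^1$ because $\int j=0$. □

A *form* will mean a countable sum $Q(S)=\sum_i(\int j_i\cdot S)^2$ with $j_i$ as in Lemma 5.2. We put $\tau(Q)=\sum_i\|j_i\|_*^2$.

**Lemma 5.3.** If $Q(h)\le\mathcal E[h]$ for all test functions $h$, then for $0<\lambda<1$
$$\mu(Q\ge x)\le\exp\Big(-\frac{\lambda x}2+\frac{\lambda\,\tau(Q)}{2(1-\lambda)}\Big).$$

*Proof:* By monotone convergence we may take the sum finite. The Gram matrix $\mathsf G$ of the $j_i$ for $\|\cdot\|_*$ satisfies $\mathsf G\le1$. Write $e^{\lambda Q/2}$ as a Gaussian average of exponentials of linear functionals. Lemma 5.2 gives
$$\langle e^{\lambda Q/2}\rangle\le\det(1-\lambda\mathsf G)^{-1/2}\le\exp\frac{\lambda\operatorname{tr}\mathsf G}{2(1-\lambda)},$$
and Markov's inequality applies. □

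For a probability density $P$, let $\operatorname{Var}_P(S)=\frac12\iint P(s)P(t)|S_s-S_t|^2$. We write $\operatorname{Var}_J$ when $P$ is uniform on $J$. Expansion in an orthonormal basis shows that these are forms. For disjoint intervals, (5.1) gives
$$\beta\sum_J\operatorname{Var}_J(h)\le\mathcal E[h].\tag{5.2}$$
The number $\tau(Q)$ is the mean of $Q$ for a Gaussian process with independent components whose increments have variance
$$\int\frac{2(1-\cos kt)}{\mathcal E(k)}\frac{dk}{2\pi}=\frac2{\pi^2\beta}\big(\log(1+|t|)+O(1)\big).\tag{5.3}$$
In particular, for a unit vector $e$ and $|J|\ge1$,
$$\tau\big(\operatorname{Var}_J(e\cdot S)\big)=\frac{\log|J|+O(1)}{\pi^2\beta}.\tag{5.4}$$

### 5.2 The length of block means

Fix $0<\varepsilon<1/10$ and set
$$p=\lceil\beta^{1/4}\rceil,\quad n=2^p,\quad\ell_j=n^j,\quad\sigma=\frac{\log n}{\pi^2\beta},\quad\rho_j=1-(1+\varepsilon)\frac{\log\ell_j}{\beta_*}.$$
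The blocks of level $j$ are the intervals $[r\ell_j,(r+1)\ell_j)$, $r\in\mathbb Z$.

**Proposition 5.4.** Let $\beta$ be large, depending on $\varepsilon$ and $N$. Suppose that $\rho_j\ge\varepsilon$ and that $I$ is a union of $K\ge\beta^5$ blocks $J$ of level $j$. Then
$$\mu\Big(\frac1K\sum_{J\subset I}(\rho_j-|m_J|^2)_+>\varepsilon\Big)\le e^{-\beta^2}.$$

*Proof:* Let $\sigma'=(1+\varepsilon)\sigma$. For a block $J$ of positive level with children $J_1,\dots,J_n$, put $d_r=m_{J_r}-m_J$ and $\Sigma=\frac1n\sum_rd_r\otimes d_r$. We call $J$ *regular* if
$$\Sigma\le\sigma',\qquad\max_r|d_r|\le\beta^{-1/10}.$$
A block of level 0 is regular if $1-|m_J|^2\le\beta^{-1/2}$.

*Few blocks are irregular.* If $J$ is irregular, one of the following forms exceeds the stated threshold $x$. The values of $\tau$ come from (5.4).

1. $Q=\beta\,e\cdot\Sigma e$, with $e$ in a finite net of $\mathbb S$ depending only on $\varepsilon$. Here $x=(1+3\varepsilon/4)\beta\sigma$ and $\tau(Q)=\beta\sigma+O(1)$.
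2. $Q=\beta|m_{J''}-m_{J'}|^2$, where $J'$ is one of the $n-1$ intervals bisected in passing from $J$ to its children, and $J''$ is a half of $J'$. Each $d_r$ is a sum of $p$ such differences. Here $x=\beta^{4/5}/p^2\ge c\beta^{3/10}$ and $\tau(Q)=O(1)$.
3. At level 0, $Q=\beta\operatorname{Var}_J(S)=\beta(1-|m_J|^2)$. Here $x=\beta^{1/2}$ and $\tau(Q)=O(1)$.

In each case $x\ge(1+\varepsilon/2)\tau(Q)$. Take $v$ distinct blocks of one level and choose one form for each. By (5.2) the sum of these forms is at most $\mathcal E$. Lemma 5.3 with $\lambda=\varepsilon/8$ bounds the probability that all exceed their thresholds by $e^{-c_\varepsilon\sum x}$. Summing over the choices, the $v$ blocks are all irregular with probability at most $\zeta^v$, where $\zeta=e^{-c'_\varepsilon\beta^{1/4}}$.

At each level up to $j$ there are $K'\ge\beta^5$ blocks in $I$. With $v=\lceil K'/\beta^2\rceil$ we have
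$$\binom{K'}v\zeta^v\le(e\beta^2\zeta)^v\le e^{-\beta^3}.$$
Also $j\sigma\le1$. So outside an event of probability $e^{-\beta^2}$, the fraction of irregular blocks is at most $\beta^{-2}$ at every level. We assume this from now on.

*A deterministic recursion.* Let $F_i(m)=(\rho_i-|m|^2)_+^3$. Its Hessian is Lipschitz on the unit ball. Let $\bar F_i$ be the average of $F_i(m_J)$ over the blocks of level $i$ in $I$.

Take a regular block $J$ of level $i+1\le j$, and write $m=m_J$ and $y=(\rho_i-|m|^2)_+$. The Hessian of $F_i$ at $m$ is $-6y^2+24y\,m\otimes m$. Taylor's formula and $0\le\Sigma\le\sigma'$ give
$$\frac1n\sum_rF_i(m+d_r)\ge y^3-3(N-1)\sigma'y^2-\sigma'\big(3y^2-12y|m|^2\big)_+-C\beta^{-1/10}\sigma.$$
The positive part vanishes unless $y>4|m|^2$. In that case $y>\frac45\rho_i\ge\frac45\varepsilon$, so it is always at most $4y^3/\varepsilon$. Since $\rho_{i+1}=\rho_i-(N-1)\sigma'$, we also have
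$$F_{i+1}(m)=y^3-3(N-1)\sigma'y^2+O(\sigma^2).$$
On irregular blocks we use $F_{i+1}\le1$. It follows that
$$\bar F_{i+1}\le(1+C_\varepsilon\sigma)\bar F_i+C_\varepsilon\beta^{-1/10}\sigma+\beta^{-2}.$$
As $\bar F_0\le2\beta^{-3/2}$ and $j\sigma\le1$, we get $\bar F_j\le C_\varepsilon\beta^{-1/10}\le\varepsilon^3$. Jensen's inequality completes the proof. □

**Theorem 5.5.** Let $N\ge2$ and suppose Assumption 5.1. In both models, as $\beta\to\infty$,
$$\frac{\log\chi}\beta\to\frac{\pi^2}{N-1},\qquad G(\lfloor e^{s\beta_*}\rfloor)\to(1-s)_+\quad\text{for every }s>0.$$

*Proof:* Let $s\in(0,1)$ and $r=\lfloor e^{s\beta_*}\rfloor$. If $L$ is the largest dyadic number not exceeding $r$, then $G(r)\le b(L)^2$. Proposition 4.2, applied with any smaller $s$, gives $\limsup G(r)\le1-s$.

Choose $j$ with $\ell_{j-2}\le r<\ell_{j-1}$. Then $\rho_j\to1-(1+\varepsilon)s$, which exceeds $\varepsilon$ when $\varepsilon$ is small. For a block $J$ of level $j$, Proposition 5.4, stationarity and the monotonicity of $G$ give
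$$\rho_j-2\varepsilon\le\langle|m_J|^2\rangle\le G(r)+3/n.$$
Hence $G(r)\to1-s$. The case $s\ge1$ follows by monotonicity. Finally $\chi\ge rG(r)$ for every $s<1$, and Theorem 4.5 is the matching upper bound. □

## 6 The effective charging energy

We now consider the rotor with $N=2$, so that $\beta_*=\pi^2\beta=g/2$. Write $S_t=e^{i\phi_t}$ with $\phi$ continuous, and let $\mathsf L=-i\partial_\phi$ and $E_C=1/2M$. A gate charge $\vartheta$ replaces $E_C\mathsf L^2$ by $E_C(\mathsf L+\vartheta)^2$. Denote the resulting operator by $H_\vartheta$. The functional integral gives
$$\langle e^{i\vartheta(\phi_t-\phi_0)}\rangle=\big(\varphi_{\rm g},e^{-t(H_\vartheta-E)}\varphi_{\rm g}\big),\qquad\vartheta\in\mathbb C.$$
For real $\lambda$ we have $\operatorname{Re}H_{i\lambda}\ge E-E_C\lambda^2$, and hence
$$\langle e^{\lambda(\phi_t-\phi_0)}\rangle\le e^{\lambda^2t/2\beta}.\tag{6.1}$$
Expanding to second order in $\vartheta$, we find
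$$V(t):=\langle(\phi_t-\phi_0)^2\rangle=\frac tM-\frac2{M^2}\int_0^t(t-s)\big(\mathsf L\varphi_{\rm g},e^{-s(H-E)}\mathsf L\varphi_{\rm g}\big)ds.$$
So $V(t)/t$ is nonincreasing. The effective charging energy is defined as the second-order coefficient in the perturbation series of the ground state energy in $\vartheta$:
$$E_C^*=E_C-\frac1{M^2}\big(\mathsf L\varphi_{\rm g},(H-E)^{-1}\mathsf L\varphi_{\rm g}\big)=\inf_{t>0}\frac{V(t)}{2t}.\tag{6.2}$$

To bound $V$ from above we count the places where the harmonic extension of $S$ is small. For $z=x+iy$ with $y>0$, let
$$P_z(t)=\frac1\pi\frac y{(t-x)^2+y^2},\qquad U(z)=\int P_z(t)S_t\,dt.$$
Fix $0<\varepsilon<1/10$ and let $y_0=2^{-\lceil\varepsilon\beta\rceil}$. Let $T$ be the largest dyadic number not exceeding $e^{(1-3\varepsilon)\beta_*}$.

**Lemma 6.1.** Suppose Assumption 5.1, and let $\beta$ be large depending on $\varepsilon$. For $y_0\le y\le T$ there are events $B_z$ with $\mu(B_z)\le e^{-\beta^2/2}$ such that $Y_z=\{|U(z)|\le\varepsilon\}\setminus B_z$ satisfies
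$$\mu(Y_z)\le p_z:=y\,e^{-\beta_*+C\varepsilon\beta}.$$
Moreover $\mu(Y_z\cap Y_{z'})\le p_zp_{z'}$ whenever the hyperbolic distance between $z$ and $z'$ exceeds a constant $d_\varepsilon$.

*Proof:* The form $\mathcal E_0$ is invariant under Möbius maps. Map the half-plane to the disc with $z\mapsto0$, and let $h_r$ be the Fourier coefficients of $h$ on the circle. Then
$$\mathcal E_0[h]=2\beta_*\sum_r|r||h_r|^2,\qquad\operatorname{Var}_{P_z}(h)=\sum_{r\ne0}|h_r|^2.$$
So in the Hilbert space of $\mathcal E_0$, the form $2\beta_*\operatorname{Var}_{P_z}$ is given by a compact operator $0\le\mathsf A_z\le1$.

Any pair $z,z'$ can be mapped to $i,iy$. Dilations are unitary on this space and tend weakly to zero. By compactness, $\|\mathsf A_z^{1/2}\mathsf A_{z'}^{1/2}\|\to0$ as the distance grows. Thus, beyond some distance $d_\varepsilon$,
$$\|\mathsf A_z+\mathsf A_{z'}\|\le1+\|\mathsf A_z^{1/2}\mathsf A_{z'}^{1/2}\|\le1+\varepsilon.\tag{6.3}$$

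We construct forms $Q_z\le2\beta_*\operatorname{Var}_{P_z}$ such that
$$\tau(Q_z)\le C\beta^{1/4},\qquad Q_z\ge2(\beta_*-\log_+y-C\varepsilon\beta)\ \text{ on }Y_z.\tag{6.4}$$
If $y<n$, take $B_z=\emptyset$ and $Q_z=2\beta_*\operatorname{Var}_{P_z}(S)=2\beta_*(1-|U(z)|^2)$. Then (6.4) follows from (5.3).

Otherwise choose $j$ with $n\ell_j\le y<n^2\ell_j$, and note that $\rho_j\ge2\varepsilon$. For a block $J$ of level $j$, let $\tilde m_J$ be the mean of $S$ over $J$ with weight $P_z$. Since $|(\log P_z)'|\le1/y$, we have $|\tilde m_J-m_J|\le C/n$. Take
$$Q_z=2\beta_*\Big(\sum_JP_z(J)|\tilde m_J|^2-|U(z)|^2\Big).$$
The bracket is $\operatorname{Var}_{P_z}(S)$ minus the mean variance within blocks. Hence (5.3) gives $\tau(Q_z)\le C\log(y/\ell_j)+C\le C\beta^{1/4}$.

Cover $[x-y/\varepsilon,x+y/\varepsilon]$ by at most $Cn^2/\varepsilon$ disjoint intervals, each made of $\lceil\beta^5\rceil$ blocks. On each of them $P_z$ is constant up to a factor $1+o(1)$, and together they carry mass at least $1-\varepsilon$. Let $B_z$ be the union of their exceptional events in Proposition 5.4. Off $B_z$ we have $\sum_JP_z(J)|\tilde m_J|^2\ge\rho_j-C\varepsilon$, which proves (6.4).

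Now apply Lemma 5.3 with $\lambda=1-\varepsilon$ to $Q_z$ and, using (6.3), to $(Q_z+Q_{z'})/(1+\varepsilon)$. Since $\log_+y\le\log y+C\varepsilon\beta$, both bounds follow. □

**Theorem 6.2.** Let $N=2$. For all $\alpha,M,\Lambda>0$,
$$E_C^*\ge\frac{E_C}{2+\chi}>0.$$
Moreover, as $g=2\pi^2\beta\to\infty$, uniformly under Assumption 5.1,
$$E_C^*=E_C\,e^{-g/2+o(g)}.$$

*Proof: Lower bound.* Let $f(s)=(1-|s|/t)_+$ and $A=(2\phi_0-\phi_{-t}-\phi_t)/t$. Inequality (3.2) holds for $A$, as one sees by applying it to $r\sin(A/r)$ and letting $r\to\infty$. We have $\delta_fA=2/t$ and $\langle A^2\rangle\le4V(t)/t^2$. Since $\|f(\cdot+r)-f\|_2^2\le2r^2/t$, we also have $\langle q_f\rangle\le\beta(2+\chi)/t$. Thus
$$\frac{V(t)}t\ge\frac1{\beta(2+\chi)},$$
which is the first claim. With Theorem 4.5 it gives $E_C^*\ge E_Ce^{-\beta_*-o(\beta)}$.

*Upper bound.* We have $|\nabla U(z)|\le C/y$. For $y=y_0,2y_0,\dots,T/2$, tile the strip $[0,T]\times[y,2y]$ by squares of side $\delta y$. Here $1/\delta$ is dyadic, depends only on $\varepsilon$, and is so large that $U$ varies by at most $\varepsilon/2$ on each square.

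Assign to each edge of the tiling the principal value of the increment of $\arg U$, antisymmetrically in its orientation, with $\arg0=0$. A square has at most five edges, so the circulation around it is at most $5\pi$ in modulus. The circulation vanishes unless $|U|\le\varepsilon$ at the lower left corner. Let $\mathcal N$ be the number of such corners.

Let $\Theta$ be the sum of the increments along the bottom side of the tiled rectangle. The other three sides have at most $C_\varepsilon\beta$ edges. Summing the circulations gives
$$|\Theta|\le C_\varepsilon\beta+5\pi\mathcal N.\tag{6.5}$$

Let $t_r=r\delta y_0$, and suppose that for all grid points in $[0,T]$
$$|\phi_{t_{r+1}}-\phi_{t_r}|\le\tfrac12,\qquad|U(t_r+iy_0)-S_{t_r}|\le\tfrac12.\tag{6.6}$$
Then $|\phi_T-\phi_0-\Theta|\le\pi/3$. By (6.1), both quantities in (6.6) have $L^q$ norm at most $C_qy_0^{1/4}$ for every $q$. For the second, split the Poisson integral at distance $\sqrt{y_0}$ from $t_r$.

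There are at most $e^{C\beta}$ grid points and squares. Let $\mathcal B$ be the event that (6.6) fails, or that $B_z$ occurs at some lower left corner $z$. Choosing $q$ large, depending on $\varepsilon$, we get $\mu(\mathcal B)\le T^{-2}$ for large $\beta$. By (6.1) and the Schwarz inequality, $\mathcal B$ contributes at most $C$ to $V(T)$.

The strip at height $y$ has $T/(\delta^2y)$ squares, and there are $O(\beta)$ strips. Hence $\sum_zp_z\le e^{C\varepsilon\beta}$. Each corner has at most $C_\varepsilon$ others within hyperbolic distance $d_\varepsilon$. Lemma 6.1 gives
$$\langle\mathcal N^2\,1_{\mathcal B^c}\rangle\le C_\varepsilon\sum_zp_z+\Big(\sum_zp_z\Big)^2\le e^{C\varepsilon\beta}.$$
With (6.5) this yields $V(T)\le e^{C\varepsilon\beta}$. By (6.2),
$$E_C^*/E_C\le\beta V(T)/T\le e^{-\beta_*+C\varepsilon\beta}.$$
The constant $C$ does not depend on $\varepsilon$, which is arbitrary. The theorem follows. □
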